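\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{cite}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\HH}{\mathcal H}
\newcommand{\XX}{\mathcal X}
\newcommand{\EE}{\mathcal E}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\JJ}{\mathcal J}
\newcommand{\sU}{\mathsf U}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\nin}[1]{\|#1\|_{\mathrm{in}}}
\newcommand{\nout}[1]{\|#1\|_{\mathrm{out}}}

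\begin{document}

\title{On Fourier's law for a deterministic chain of anharmonic oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a chain of anharmonic oscillators evolving by the split-step discrete nonlinear Schr\"odinger map. The dynamics is deterministic and symplectic, and it conserves $\sum_x|\psi_x|^2$. We prove that this chain obeys Fourier's law at every sufficiently high temperature: with heat baths at the two ends only, $N$ times the conductance of the chain of length $N$ converges to a positive constant, and the temperature profile in linear response becomes linear. The constant is given by the Green--Kubo formula of the infinite chain, and it also governs the diffusion of energy correlations. No parameter is scaled with $N$.
\end{abstract}

\section{Introduction and main result}

A chain of $N$ oscillators placed between two heat baths is expected to carry a stationary current of order $1/N$, with a coefficient given by the Green--Kubo formula. This is Fourier's law, and deriving it from a deterministic bulk dynamics is a long-standing problem \cite{BLR}. Chains of rotors are among the main candidates \cite{GLPV}. Their steady state was constructed for three and four rotors in \cite{CEP,CE}, and Cuneo and Poquet \cite{CP} showed that already two rotors relax no faster than a stretched exponential. The reason is that a rotor of high energy turns so fast that its interactions average out.

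Fourier's law is known for several models with noise in the bulk, see for example \cite{KMP,BO}. For deterministic dynamics, Bricmont and Kupiainen \cite{BK} proved diffusion for coupled maps in which hyperbolic variables drive the energies without feedback. Canestrari, Liverani and Olla \cite{CLO} derived the heat equation for a harmonic chain in an external chaotic field whose speed grows with $N$. Other results involve a limit of weak coupling \cite{DL} or of rare collisions \cite{piston}. We know of no earlier proof of Fourier's law for an interacting symplectic chain with fixed parameters.

We give such a proof here. Our oscillators are again rotors whose speed grows with their energy, but the couplings act at discrete times. The fast rotation then scrambles the phases instead of switching the interaction off. Up to conventions, the model is the nonlinear optical Galton board of \cite{NPR}. Its thermalization was observed numerically in \cite{DDB}, and a close variant is studied in \cite{MF}. The autonomous chain of \cite{CP} is not covered (see Remark~\ref{r:end}).

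Each site $x\in\mathbb Z$ carries an amplitude $\psi_x\in\mathbb C$, and we call $e_x=|\psi_x|^2$ its energy. Fix $\theta\in(0,\pi/2)$. The step from time $t$ to time $t+1$ is $\Phi_t=R\circ S_t\circ R$, where
\begin{equation}\label{e:model}
(R\psi)_x=e^{i|\psi_x|^2}\psi_x~,\qquad
\begin{pmatrix}(S_t\psi)_x\\ (S_t\psi)_{x+1}\end{pmatrix}
=\begin{pmatrix}\cos\theta& i\sin\theta\\ i\sin\theta&\cos\theta\end{pmatrix}
\begin{pmatrix}\psi_x\\ \psi_{x+1}\end{pmatrix}
\quad\text{for }x\equiv t~.
\end{equation}
All congruences are modulo $2$. In the variables $e_x$ and $\arg\psi_x$, the map $R$ is the free motion of rotors with Hamiltonian $e_x^2/2$, and $S_t$ is generated by the coupling $2\theta\sqrt{e_xe_{x+1}}\cos(\arg\psi_{x+1}-\arg\psi_x)$. The dynamics is analytic, symplectic and reversible. For $x\equiv t$, the energy of the pair $(x,x+1)$, which the step conserves, and the current through it are
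\[
\bar e_{x,t}=e_x(t)+e_{x+1}(t)~,\qquad j_{x,t}=e_{x+1}(t+1)-e_{x+1}(t)~.
\]
The Gibbs measures $\mu_T=\prod_x(\pi T)^{-1}e^{-e_x/T}\mathrm d^2\psi_x$ are invariant.

To couple the sites $1,\dots,N$ to heat baths, we draw $\psi_0$ and $\psi_{N+1}$ afresh before each step, from the Gibbs distributions at temperatures $T_L$ and $T_R$. This is a Langevin thermostat in discrete time. The resulting chain has a unique steady state, which is $2$-periodic in time (Lemma~\ref{l:steady}). In this state, the mean $J_N$ of $j_{x,t}$ is the same for $0\le x\le N$. We denote by $\mathcal T_{N,x}$ the mean of $e_x(t)$ for $t\equiv x$.

\begin{theorem}\label{t:main}
For each $\theta\in(0,\pi/2)$ there is $T_0$ such that the following holds for all $T\ge T_0$.
\begin{itemize}
\item[(i)] Let $c_t=\sum_{x\equiv t}\mu_T(j_{x,t}\,j_{0,0})$. The Green--Kubo conductivity
\[
\kappa=\lim_{z\uparrow1}\frac1{T^2}\Big(\frac{c_0}2+\sum_{t\ge1}z^tc_t\Big)
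\]
exists, is finite and positive, and satisfies $\kappa=\tan^2\theta+O(T^{-1/8})$.
\item[(ii)] Fourier's law holds. With the derivatives taken at $T_L=T_R=T$,
\[
\lim_{N\to\infty}N\,\frac{\partial J_N}{\partial T_L}=\kappa~,\qquad
\lim_{N\to\infty}\ \max_{1\le x\le N}\Big|\frac{\partial\mathcal T_{N,x}}{\partial T_L}-\Big(1-\frac xN\Big)\Big|=0~.
\]
\item[(iii)] Energy correlations in the infinite chain follow the heat equation $\partial_t=\frac\kappa2\partial_x^2$, in the sense that for all $\lambda>0$,
\[
\lim_{k\to0}k^2\sum_{t\ge0}(1-\lambda k^2)^t\sum_{x\equiv t}e^{ikx}\,\mathrm{Cov}_{\mu_T}(\bar e_{x,t},\bar e_{0,0})=\frac{2T^2}{\lambda+\kappa/2}~.
\]
\item[(iv)] The measure $\mu_T$ is mixing for $\Phi_1\circ\Phi_0$, and the energy is the only extensive conserved quantity, in the sense of property {\rm(B)} below.
\end{itemize}
\end{theorem}

The diffusivity is $\kappa/2$ because each bond is active every second step. The value $\tan^2\theta$ is the conductivity that one would obtain with independent random phases.

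We need some notation for the proof. We divide $\psi$ by $\sqrt T$, so that the Gibbs measure becomes $\mu=\mu_1$ and $R$ multiplies $\psi_x$ by $e^{iT|\psi_x|^2}$. The constants $c,C>0$ depend only on $\theta$. For one site, the Wick monomials
\[
\ket{a,b}={:}\psi^a\bar\psi^b{:}\,/\sqrt{a!\,b!}~,\qquad a,b\in\mathbb N=\{0,1,\dots\}~,
\]
form an orthonormal basis, with $\ket{0,0}=1$ and $\ket{1,1}=|\psi|^2-1$. Their products form a basis of the space $L^2_0(\mu)$ of functions of mean zero. This basis is indexed by the \emph{configurations} $\omega:\mathbb Z\to\mathbb N^2$ of finite, non-empty support. The smallest and largest points of the support are the left and right \emph{ends} of $\omega$.

To keep track of the parity $\sigma$ of time, we let $\HH=L^2_0(\mu)\oplus L^2_0(\mu)$, with basis indexed by $(\omega,\sigma)$. The unitary operator $U$ sends $f$ in the component $\sigma$ to $f\circ\Phi_\sigma^{-1}$ in the component $\sigma+1$. Time reversal $\Theta$ sends it to $\psi\mapsto f(\bar\psi)$ in the component $\sigma+1$, and $\Theta U\Theta=U^*$. Both commute with the translation $\tau$, which shifts $\omega$ by one site and changes $\sigma$.

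The space $\XX$ of \emph{extensive observables} (see \cite{Spohn}) is the $\ell^2$ space on the classes of $(\omega,\sigma)$ modulo $\tau$. If $f\in\HH$ depends on finitely many sites, we define $[f]\in\XX$ by summing its coefficients over each class. Then $\ip{[f]}{[f']}=\sum_n\ip{f}{\tau^nf'}$. An operator $X$ commuting with $\tau$ acts on $\XX$ by $X[f]=[Xf]$. Let $\HH_x$, respectively $\HH_x'$, be spanned by the $(\omega,\sigma)$ with right end in $\{x,x+1\}$ and $\sigma\equiv x$, respectively $\sigma\not\equiv x$. The map $[\,\cdot\,]$ identifies each of these subspaces with $\XX$, and $U\HH_x=\HH_x'$. Hence $U$ is unitary on $\XX$. Moreover, inequalities between translation invariant operators that preserve every $\HH_x$ remain true on $\XX$.

Let $\eps_x^+$ and $\eps_x^-$ be the function $e_x-1$, placed in the component $\sigma\equiv x$ and $\sigma\not\equiv x$ respectively. With $p=\sin^2\theta$ and $r=\cos^2\theta$, \eqref{e:model} gives
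\begin{equation}\label{e:Ueps}
U\eps_x^+=r\eps_x^-+p\eps_{x+1}^++s_x~,\qquad U\eps_{x+1}^-=p\eps_x^-+r\eps_{x+1}^+-s_x~,
\end{equation}
where $s_x$ is a real multiple of $\mathrm{Im}(\psi_x\bar\psi_{x+1})\circ R^{-1}$, and $\|s_x\|^2=2pr$. We set $s_x'=\Theta s_x$. The current is then
\begin{equation}\label{e:current}
j_x=U^*\eps_{x+1}^+-\eps_{x+1}^-=p(\eps_x^+-\eps_{x+1}^-)-s_x'~.
\end{equation}
We write $s,s',j\in\XX$ for the images of $s_x,s_x',j_x$, and we set $h=[\eps_0^+]+[\eps_0^-]$ and $g=[\eps_0^+]-[\eps_0^-]$. The vectors $g$ and $h$ have norm $\sqrt2$, and they are orthogonal to each other and to $s$ and $s'$. We have $Uh=h$ and
\begin{equation}\label{e:algebra}
(1-U)g=2rg-2s~,\quad(1-U^*)g=2rg+2s'~,\quad j=pg-s'~,\quad Uj=pg+s~.
\end{equation}
Finally, a \emph{damping} is an operator on $\HH$ or $\XX$ that multiplies each basis vector by a number of modulus at most $1$, depending only on $\sigma$ and on the support of $\omega$.

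\begin{proof}[Proof of Theorem~\ref{t:main}]
In Propositions~\ref{p:AB} and~\ref{p:C} below, we show that for large $T$ there is a quadratic form $\EE$ on $\HH$ and on $\XX$, with values in $[0,\infty]$ and with $\EE(g)<\infty$, which has the following properties.
\begin{itemize}
\item[(A)] Let $E$ be a damping, and let $w=\sum_{t\ge0}(EU)^t\phi$ converge absolutely. If $\phi\in\HH$ is a sum of $n$ distinct $s_x$, then $\EE(w)+|\ip\phi w|\le Cn$. If $\phi=s$, then $\EE(w)\le C$ and $|\ip{s'}w|\le CT^{-1/8}$. If $\phi=h$, then $\EE(w)\le C|\ip hw|$. Moreover, $\EE([f])\le(N+2)\EE(f)$ if $f\in\HH$ depends only on the sites $1,\dots,N$.
\item[(B)] On $\HH$, $U^t\to0$ weakly. On $\XX$, the kernel of $1-U$ is $\mathbb Ch$.
\item[(C)] There is a number $\beta$ such that $\ip{s'}{F_n}\to\alpha\beta$ for every sequence $F_n\in\XX$ with $\sup_n\EE(F_n)<\infty$ and $(1-U)F_n\to\alpha s$ weakly.
\end{itemize}
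More generally, assume that $\EE(F_n)$ is bounded and that $(1-U)F_n\to\alpha s+\alpha'g$ weakly. Applying (C) to $F_n-\alpha'g/2r$ and using \eqref{e:algebra}, we find
\begin{equation}\label{e:Cprime}
\ip{s'}{F_n}\to(\alpha+\alpha'/r)\beta~,\qquad r\ip g{F_n}+\ip{s'}{F_n}\to\alpha'~.
\end{equation}
Part (iv) is (B). We prove the other parts with $\kappa=p/r-\beta/r^2$.

\smallskip
(i) We have $c_t=T^2\ip j{U^tj}$ and $\|j\|^2=2p$. By \eqref{e:algebra}, $Uj=\frac p{2r}(1-U)g+\frac1rs$. Let $F_z=(1-zU)^{-1}s$. By (B) and the spectral theorem, $(1-zU)^{-1}(1-U)g\to g$ and $(1-U)F_z\to s$ as $z\uparrow1$. By (A) with $E=z$ and by \eqref{e:Cprime}, we have $|\beta|\le CT^{-1/8}$ and $\ip j{F_z}\to-\beta/r$. Therefore
\[
\tfrac12\|j\|^2+z\ip j{(1-zU)^{-1}Uj}\ \longrightarrow\ p+\frac{p^2}r-\frac\beta{r^2}=\kappa~,
\]
which is positive if $T_0$ is large enough.

\smallskip
(ii) Let $E$ be the projection onto the configurations supported in $\{1,\dots,N\}$. By Lemma~\ref{l:steady}, the series $f=\sum_{t\ge0}(EU)^t\eps_0^+$ converges, and
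\[
\JJ:=\frac{\partial J_N}{\partial T_L}=\ip{j_x}f~,\qquad \frac{\partial\mathcal T_{N,x}}{\partial T_L}=\ip{\eps_x^+}f=:u_x~.
\]
For $1\le y\le N$, let $\phi_y=\sum_{0<x<y}s_x$ and $w_y=\sum_{t\ge0}(EU)^t\phi_y$. With $\delta=1/(rN+1)$, set
\[
\bar f=\sum_{x=0}^N\big((1-r\delta x)\,\eps_x^++(1-r\delta x-\delta)\,\eps_{x+1}^-\big)~.
\]
The coefficient of $\eps_{N+1}^-$ vanishes, and \eqref{e:Ueps} gives $(1-EU)\bar f=\eps_0^+-\delta\phi_N$. Since $(EU)^t\bar f\to0$, it follows that $f=\bar f+\delta w_N$.

We have $u_0=1$. By stationarity, $u_{x+1}=\ip{\eps_{x+1}^-}f+\JJ$ for $x<N$. Thus \eqref{e:current} reads $p(u_x-u_{x+1})=r\JJ+\delta\ip{s_x'}{w_N}$ for $0\le x<N$, and $pu_N=\JJ$ for $x=N$. By time reversal, $\ip{\Theta\phi_y}{w_N}=\ip{\Theta\phi_N}{w_y}=\ip{s'}{[w_y]}$. Summing over $x<y$, we obtain
\begin{equation}\label{e:balance}
p(1-u_y)=ry\JJ+\delta\ip{s'}{[w_y]}~.
\end{equation}

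We apply (C) to $[w_y]/N$, on which $\EE$ is bounded by (A). We have $(1-U)w_y=\phi_y-\rho$, where $\rho=(1-E)Uw_y$ satisfies
\[
\|\rho\|^2=\|w_y\|^2-\|w_y-\phi_y\|^2\le2|\ip{\phi_y}{w_y}|\le CN~.
\]
Every configuration in $\rho$ has its left end at $0$ or its right end at $N+1$. Each class therefore occurs at most twice, and $\|[\rho]\|^2\le CN$. Hence $(1-U)[w_y]/N\to\alpha s$ whenever $y/N\to\alpha$, and (C) gives $\ip{s'}{[w_y]}=\beta y+o(N)$ uniformly in $y$. Taking $y=N$ in \eqref{e:balance} yields $N\JJ\to\kappa$. Since $r\kappa+\beta/r=p$, it then yields $1-u_y=y/N+o(1)$ uniformly in $y$.

\smallskip
(iii) Let $\varsigma$ multiply $(\omega,\sigma)$ by $1$ if the right end is congruent to $\sigma$, and by $-1$ otherwise. Under $U$, a vector of $\HH_x$ passes to $\HH_{x+1}$ or $\HH_{x-1}$ according to the resulting value of $\varsigma$. The quantity in (iii) is therefore $T^2k^2\ip hw$, where
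\[
w=(1-EU)^{-1}h~,\qquad E=ze^{ik\varsigma}~,\qquad z=1-\lambda k^2~.
\]
The vectors $k^2w$ are bounded as $k\to0$, and $(1-U)k^2w\to0$. By (B), we may assume along a subsequence that $k^2w\to\alpha h$ weakly. Let $F=kw$. Then $\EE(F)$ is bounded by (A), and
\begin{equation}\label{e:fibre}
(1-U)F=kh+(E-1)UF\ \longrightarrow\ i\alpha\,\varsigma h=i\alpha g\quad\text{weakly}~.
\end{equation}
By \eqref{e:Cprime}, $\ip gF\to i\alpha(\kappa+1)$, and hence $\ip g{UF}\to i\alpha(\kappa-1)$. Taking the scalar product of the identity in \eqref{e:fibre} with $h/k$ gives
\[
0=2+\frac{z\cos k-1}{k^2}\ip h{k^2w}+iz\,\frac{\sin k}k\ip g{UF}\ \longrightarrow\ 2-\alpha(2\lambda+1)-\alpha(\kappa-1)~.
\]
Thus $\alpha=1/(\lambda+\kappa/2)$ along every subsequence, and $k^2\ip hw\to2\alpha$ as claimed.
\end{proof}

\section{Construction of the quadratic form}

We construct a bounded operator $\QQ_0$ whose expectation can only increase under $U$. It depends only on the right end of a configuration. If an observable depends on the phase at its right end, the rotation makes it highly oscillatory there. The next coupling then moves the end to the right with high probability, and the process repeats. Only functions of the energy of the last pair escape this mechanism. We need no information about the dynamics behind the end, and in particular no hyperbolicity.

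This is a positive commutator argument in the sense of Putnam and Kato \cite{Putnam,Kato}. Following the end of the support is standard for random circuits \cite{NVH}, and the picture of diffusion as a leak into spreading observables comes from \cite{KVH,RPK}. The ends of the support are also used in \cite{Shiraishi} to exclude local conserved quantities. Our weights are similar in spirit to the escape functions of \cite{FRS}.

\begin{definition}
A site in the state $\ket{a,b}$ is \emph{fast} if $a\ne b$. It is \emph{slow}, and holds $a$ \emph{quanta}, if $a=b$. We write $Q$ for the projection onto the fast states, $P_n$ for the projection onto $\ket{n,n}$, and $\NN=a+b+1$ and $m=a-b$ for the corresponding diagonal operators.
\end{definition}

The slow states span the functions of $|\psi|^2$. On one site, $Vf=f\circ R^{-1}$ acts as multiplication by $e^{-iTm|\psi|^2}$ on each eigenspace of $m$. On the range of $Q$, we set $Y=\NN^{1/8}|m|^{-1/2}$. The nonlinearity enters only through the following bound.

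\begin{lemma}\label{l:twist}
On the range of $Q$, we have $V^{\mp2}\NN^{-1/8}V^{\pm2}\le T^{-1/4}\,Y$.
\end{lemma}
\begin{proof}
Write $\psi=u_1+iu_2$. Multiplication by $\pi^{-1/2}e^{-|u|^2/2}$ maps the one-site space unitarily onto $L^2(\mathbb R^2)$, where $\NN=\frac12(-\nabla^2+|u|^2)$ and $u_1\partial_2-u_2\partial_1=im$. For Schwartz functions $f_1,f_2$ in the same eigenspace of $m$, an integration by parts gives
\[
\int e^{i\lambda|u|^2}\big(\partial_1\bar f_1\,\partial_2f_2-\partial_2\bar f_1\,\partial_1f_2\big)\,\mathrm du=2\lambda m\int e^{i\lambda|u|^2}\bar f_1f_2\,\mathrm du~.
\]
The left-hand side is bounded by $\|\nabla f_1\|\,\|\nabla f_2\|\le2\|\NN^{1/2}f_1\|\,\|\NN^{1/2}f_2\|$. Taking $\lambda=\mp2Tm$, we get $\|\NN^{-1/2}V^{\pm2}\NN^{-1/2}\|\le1/(2Tm^2)$ on this eigenspace. Hence $V^{\mp2}\NN^{-1}V^{\pm2}\le T^{-2}m^{-4}\NN$, and the claim follows because $X\mapsto X^{1/8}$ is operator monotone.
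\end{proof}

We turn to a pair of sites. Let $S$ be composition with the inverse of the matrix in \eqref{e:model}, so that one step acts by $\sU=(V\otimes V)S(V\otimes V)$. The \emph{sector} $(A,B)$ is spanned by the vectors $\ket{a,b}\otimes\ket{A-a,B-b}$, and on it we write $L=A+B+1$. Since unitary substitutions commute with Wick ordering, $S$ preserves each sector. Let $I$ be the projection onto the functions of the total energy of the pair. Its range is spanned by the vectors
\begin{equation}\label{e:inv}
\frac1{n!}\,{:}(|\psi_1|^2+|\psi_2|^2)^n{:}\ =\sum_{i=0}^n\ket{i,i}\otimes\ket{n-i,n-i}~,\qquad n\ge0~,
\end{equation}
which $\sU$ fixes. We also introduce the projections
\[
Q_2=1\otimes Q~,\qquad\Gamma=\mathbf 1_{A=B}-I~,\qquad Z=Q\otimes(P_1+P_2)~.
\]
They commute with $V\otimes V$. Moreover, $\Gamma$ commutes with $S$, and $\Gamma Z=0$.

\begin{lemma}\label{l:split}
We have $Q_2+S^*Q_2S\ge c(1-I)$. Moreover, if $v$ is a unit vector of the sector $(A,B)$ in the range of $1\otimes(P_0+P_1+P_2)$, then
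\begin{equation}\label{e:spread}
\|(1-Q_2)S^{\pm1}v\|^2\le CL^{-1/2}~,\qquad\|(1\otimes Y^{1/2})Q_2S^{\pm1}v\|^2\le CL^{-1/8}~.
\end{equation}
\end{lemma}
\begin{proof}
The operators $1-Q_2$ and $1-S^*Q_2S$ project onto the functions invariant under two circle subgroups $G_1$ and $G_2$ of $\mathrm U(2)$. These rotate the phase along two complex lines which are neither equal nor orthogonal, so their Lie algebras generate $\mathfrak u(2)$. The compact sets $(G_1G_2)^n$ thus exhaust $\mathrm U(2)$. By Baire's theorem and compactness, one of them equals $\mathrm U(2)$. Consequently $\|f\circ u-f\|\le C(\|Q_2f\|+\|Q_2Sf\|)$ for all $u\in\mathrm U(2)$. Averaging over $u$ proves the first claim.

For the second, we show that in the state $S^{\pm1}v$, each value of $m$ at the right site has probability at most $CL^{-1/2}$. By the triangle inequality, we may take $v=\ket{A-n,B-n}\otimes\ket{n,n}$ with $n\le2$. The sector is the tensor product of the homogeneous polynomials of degree $A$ in $\psi_1,\psi_2$ and of degree $B$ in $\bar\psi_1,\bar\psi_2$, and both $S$ and $v$ factorize. The indices $a$ and $b$ of the right site are therefore independent in the state $S^{\pm1}v$.

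The characteristic function of $a$ at $t\in[-\pi,\pi]$ is the coefficient of $X_1^{A-n}X_2^n$ in
\[
(u_{11}X_1+u_{12}X_2)^{A-n}(u_{21}X_1+u_{22}X_2)^n~,
\]
where $u$ is $\mathrm{diag}(1,e^{it})$ conjugated by the matrix in \eqref{e:model} or by its inverse. Here $|u_{12}|^2=|u_{21}|^2=\varrho:=4pr\sin^2(t/2)$. For $A\ge8$, this coefficient is bounded by
\[
\sum_{i\le n}\binom ni(A\varrho)^i(1-\varrho)^{A/2-i}\le(1+A\varrho)^2e^{-A\varrho/4}\le Ce^{-cAt^2}~.
\]
By Fourier inversion, each value of $a$ has probability at most $C(1+A)^{-1/2}$. The same holds for $b$ with $B$ in place of $A$, and the bound for $m=a-b$ follows. It implies that $|m|^{-1/2}\mathbf 1_{m\neq0}$ has mean at most $CL^{-1/4}$. Since $\NN\le L$, we obtain \eqref{e:spread}.
\end{proof}

For a constant $M$ to be chosen, we define on the range of $Q$
\[
q=(1+M\NN^{-1/8})^{-1}~,\qquad q^\pm=V^{\mp1}qV^{\pm1}~,\qquad\Lambda_\pm=V^{\mp1}\NN^{1/8}V^{\pm1}~.
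\]
These operators, the powers of $\Lambda_\pm$ and the functions of $Y$ are all extended by zero to the slow states. On a pair, we set
\[
\sQ=q^+\otimes P_0-1\otimes q^-~,\qquad\sQ'=1\otimes q^+-q^-\otimes P_0~,\qquad\Delta=\sU^*\sQ'\sU-\sQ~.
\]
The next lemma is the central estimate.

\begin{lemma}\label{l:pair}
There are $M$ and $T_0$, depending only on $\theta$, such that for $T\ge T_0$ the kernel of $\Delta$ is the range of $I$, and
\begin{gather}
\Delta\ge c\,\big(\Gamma+Z+\sU^*Z\sU+\Lambda_+^{-1}\otimes P_0\big)~,\label{e:pair}\\
\|(\Lambda_-^{1/2}\otimes P_0)\,\sU f\|\le\tfrac12\|(1\otimes\Lambda_-^{1/2})f\|+C\ip f{\Delta f}^{1/2}~.\label{e:LYpair}
\end{gather}
\end{lemma}
\begin{proof}
In the variable $\varphi=(V\otimes V)f$, the operator $\Delta$ becomes
\[
\tilde\Delta=1\otimes V^2qV^{-2}+S^*(1\otimes V^{-2}qV^2)S-q\otimes P_0-S^*(q\otimes P_0)S~.
\]
It commutes with $A-B$ and vanishes on the range of $I$. Where $A=B$, the two negative terms vanish, and so do the last three terms of \eqref{e:pair}. Since $q\ge(1+M)^{-1}Q$, Lemma~\ref{l:split} gives $\tilde\Delta\ge c(1+M)^{-1}\Gamma$ there.

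We now restrict to $A\ne B$. If $T\ge M^4$, Lemma~\ref{l:twist} gives $V^{\mp2}qV^{\pm2}\ge(1+Y)^{-1}$. The first two terms of $\tilde\Delta$ are thus bounded below by
\[
D=W+S^*WS~,\qquad W=1\otimes(1+Y)^{-1}~.
\]
This operator preserves the sectors and depends neither on $M$ nor on $T$. Fix a sector with $A\ne B$. There $I=0$ and $Y\le L^{1/8}$, so Lemma~\ref{l:split} gives
\begin{equation}\label{e:Dlower}
D\ge cL^{-1/8}~.
\end{equation}
Let $\xi=\ket{A,B}\otimes\ket{0,0}$ and $\eta=S^*\xi$, with rank-one projections $P_\xi$ and $P_\eta$. The negative terms of $\tilde\Delta$ add up to $-q_L(P_\xi+P_\eta)$, where $q_L=(1+ML^{-1/8})^{-1}$.

Let $P=P_\xi+Z$. Given $\varphi$ in the sector, set $v=P\varphi$, $v'=PS\varphi$ and $n^2=\|v\|^2+\|v'\|^2$. Then
\[
n^2=\ip{Q_2Sv}{S\varphi}+\ip{Q_2S^*v'}\varphi+\ip{(1-Q_2)Sv}{S\varphi}+\ip{(1-Q_2)S^*v'}\varphi~.
\]
By the Cauchy--Schwarz inequality with weight $1+Y$ and by \eqref{e:spread}, the first two terms together are bounded by $(1+CL^{-1/8})^{1/2}\,n\,\ip\varphi{D\varphi}^{1/2}$. By \eqref{e:spread} and \eqref{e:Dlower}, the last two are bounded by $CL^{-1/4}n\|\varphi\|\le CL^{-3/16}\,n\,\ip\varphi{D\varphi}^{1/2}$. Hence there is $C_0=C_0(\theta)\ge1$ such that
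\[
P+S^*PS\le(1+C_0L^{-1/8})\,D~.
\]
We choose $M=2C_0$. Then $1-q_L(1+C_0L^{-1/8})\ge cL^{-1/8}$, and therefore
\begin{equation}\label{e:sector}
D-q_L(P_\xi+P_\eta)\ge q_L(Z+S^*ZS)+cL^{-1/8}D\ge c\big(Z+S^*ZS+L^{-1/8}P_\xi+L^{-1/4}\big)~.
\end{equation}
This proves \eqref{e:pair} and the statement about the kernel.

The square of the left-hand side of \eqref{e:LYpair} is the sum of $L^{1/8}|\ip\eta\varphi|^2$ over the sectors with $A\ne B$. Let $\varphi_{AB}$ be the component of $\varphi$ in such a sector. Splitting $\eta$ with $Q_2$ and using \eqref{e:spread}, we get
\[
L^{1/16}|\ip\eta\varphi|\le C\|(1\otimes Y^{-1/2})\varphi_{AB}\|+CL^{-3/16}\|\varphi_{AB}\|~.
\]
We take the $\ell^2$ norm over the sectors. By \eqref{e:sector}, the second term contributes at most $C\ip f{\Delta f}^{1/2}$. Inverting Lemma~\ref{l:twist} gives $Y^{-1}\le T^{-1/4}V^2\NN^{1/8}V^{-2}$, so the first contributes at most $CT^{-1/8}\|(1\otimes\Lambda_-^{1/2})f\|$. This proves \eqref{e:LYpair} for large $T_0$.
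\end{proof}

We return to the chain, and assume from now on that $T\ge T_0$. For $d\in\{0,1,2\}$, let $\Pi^d_x$ project onto the configurations in which the sites $y>x$ are all slow and hold $d$ quanta in total. Let $X$ be a self-adjoint operator on a pair which annihilates the constants, and let $X_x$ be its copy on $(x,x+1)$. On the component $\sigma$ of $\HH$, we set
\[
X\{d\}=\sum_{x\equiv\sigma}X_x\Pi^d_{x+1}~,\qquad X\{d\}'=\sum_{x\not\equiv\sigma}X_x\Pi^d_{x+1}~.
\]
These sums run over the pairs of the next step and of the previous step respectively. In each sum, the terms have orthogonal ranges. We define the projections $\DD_d=(\Gamma+Z)\{d\}$ and $\DD_d'=(\Gamma+Z)\{d\}'$, and we set $\hat\DD_d=\DD_d+U^*\DD_d'U$. With $q_x^\pm$ acting on the site $x$, let
\[
\QQ_d=\sum_{x\equiv\sigma}q_x^+\Pi_x^d-\sum_{x\not\equiv\sigma}q_x^-\Pi_x^d~,\qquad K_d=U^*\QQ_dU-\QQ_d~.
\]
In each term of $\QQ_d$, the site $x$ is the last fast site, so that $\|\QQ_d\|\le1$. The cases $d=1,2$ will be needed only for property (C).

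\begin{lemma}\label{l:comm}
On $\HH$ and on $\XX$, we have $K_0=\Delta\{0\}$ and $K_d\ge c\,\hat\DD_d-C\sum_{d'<d}\hat\DD_{d'}$ for $d=0,1,2$.
\end{lemma}
\begin{proof}
All these operators preserve each $\HH_x$, so it suffices to work on $\HH$. We write $X_1\approx X_2$ if $\pm(X_1-X_2)\le C\sum_{d'<d}\hat\DD_{d'}$. For $d=0$ this means equality.

Let $\bar\Pi^d_{x+1}$ be the product of $\Pi^d_{x+1}$ and of $I_{x+2},I_{x+4},\dots$, and let $O=1-P_0\otimes P_0$. For either parity of $x$, we claim that
\begin{equation}\label{e:replace}
\sum_xO_x(\Pi^d_{x+1}-\bar\Pi^d_{x+1})\le\sum_{d'<d}\sum_x\Gamma_x\Pi^{d'}_{x+1}~.
\end{equation}
Indeed, all the projections involved commute, and in a joint eigenspace at most one term on the left is non-zero. If there is one, some pair further to the right is slow and orthogonal to the range of $I$. That pair holds at least one quantum, so it contributes to the right-hand side.

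The projection $\bar\Pi^d_{x+1}$ commutes with the action of $\sU$ on the pairs to the right of $x+1$. Since $\pm X\le\|X\|O$, we can use \eqref{e:replace} to replace $\Pi$ by $\bar\Pi$ before and after the step. This gives $U^*X\{d\}'U\approx(\sU^*X\sU)\{d\}$ whenever $\|X\|\le1$. Next, grouping the sites into pairs in the two possible ways, we have
\[
\QQ_d=\sQ\{d\}+\sum_{n=1}^d(q^+\otimes P_n)\{d-n\}=\sQ'\{d\}'-\sum_{n=1}^d(q^-\otimes P_n)\{d-n\}'~.
\]
As $0\le q^\pm\otimes P_n\le Z$ for $n=1,2$, we conclude that $K_d\approx\Delta\{d\}$. In the same way, $\hat\DD_d\approx(2\Gamma+Z+\sU^*Z\sU)\{d\}$. The claim now follows from \eqref{e:pair}.
\end{proof}

We call a right end \emph{outgoing} if it is congruent to $\sigma$, and \emph{incoming} otherwise. The seminorms
\[
\nout f=\|(\Lambda_+^{-1/2}\otimes P_0)\{0\}f\|~,\qquad\nin f=\|(1\otimes\Lambda_-^{1/2})\{0\}f\|
\]
measure the fast outgoing and the fast incoming right ends, with a weight at most $1$ and at least $1$ respectively. By Lemma~\ref{l:pair},
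\begin{equation}\label{e:inout}
\nout f^2\le C\ip f{K_0f}~,\qquad\nin{Uf}\le\tfrac12\nin f+C\ip f{K_0f}^{1/2}~.
\end{equation}
The reflection $x\mapsto1-x$ commutes with $U$, fixes $h$, and sends $s_x$ to $-s_{-x}$. Every definition and estimate thus has a mirror version for the left end. We define $\EE(f)$ as the sum of
\begin{equation}\label{e:defE}
\nout f^2+\nin f^2+\sum_{d=0}^2\big(\|\DD_df\|^2+\|\DD_d'Uf\|^2\big)
\end{equation}
and of its mirror version. Clearly $\EE(g)<\infty$.

\begin{proposition}\label{p:AB}
Properties {\rm(A)} and {\rm(B)} hold.
\end{proposition}
\begin{proof}
For (A), it suffices by symmetry to bound \eqref{e:defE}. We have $w-\phi=EUw$. The operator $G_d=1-\QQ_d$ is non-negative and commutes with $E$, so that $\ip{w-\phi}{G_d(w-\phi)}\le\ip{Uw}{G_dUw}$. It follows that
\begin{equation}\label{e:KP}
\ip w{K_dw}\le2|\ip{G_d\phi}w|~.
\end{equation}
In all three cases $\nin\phi=0$. By \eqref{e:inout}, the numbers $a_t=\nin{(EU)^t\phi}$ satisfy $a_{t+1}\le\frac12a_t+C\|(EU)^t\phi\|$, and they are therefore summable. Thus $\nin w<\infty$, and \eqref{e:inout} gives $\nin w^2\le C\ip w{K_0w}$. Together with Lemma~\ref{l:comm}, this shows that
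\[
\EE(w)\le C\max_d|\ip{G_d\phi}w|+\text{mirror term}~.
\]
If $\phi=h$, then $G_d\phi=\phi$ for all $d$, and we are done.

Let now $\phi$ be a sum of $n$ distinct $s_x$, or let $\phi=s$ and $n=1$. The right end of $s_x$ is fast and outgoing, and its state is $V\ket{1,0}$ or $V\ket{0,1}$. Lemma~\ref{l:twist} therefore gives $\nout\phi^2\le CnT^{-1/4}$. Since $0\le1-q^+\le M\Lambda_+^{-1}$ on the fast states, we have $|\ip{G_0\phi}w|\le M\nout\phi\nout w$. By \eqref{e:inout} and \eqref{e:KP},
\[
\|\DD_0w\|^2+\|\DD_0'Uw\|^2\le C\ip w{K_0w}\le CnT^{-1/4}~.
\]
The vector $s'$ lies in the range of $\DD_0$, which gives the bound on $\ip{s'}w$. The vector $E^*\phi$ lies in the range of $\DD_0'$, so that $|\ip\phi w|\le\|\phi\|^2+|\ip{E^*\phi}{Uw}|\le Cn$. Since $G_d\phi=\phi$ for $d=1,2$, we obtain $\EE(w)\le Cn$.

Each term of $\EE(f)$ has the form $\|Xf\|^2$, where $X$ commutes with $\tau$. If $f$ depends only on the sites $1,\dots,N$, then $Xf$ depends only on the sites $0,\dots,N+1$, where each class has at most $N+2$ representatives. The Cauchy--Schwarz inequality gives $\EE([f])\le(N+2)\EE(f)$.

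For (B), let $F$ be in the kernel of $K=K_0+UK_0U^*$. By Lemma~\ref{l:pair}, only configurations with a slow right end occur in $F$, and $\DD_0F=\DD_0'F=0$. By \eqref{e:inv}, a coefficient of $F$ does not change when one quantum is moved from the right end to the next site. This move can be repeated indefinitely. In $\HH$ it produces infinitely many basis vectors, so $F=0$. In $\XX$ the same is true unless the configuration is a single quantum, so $F\in\mathbb Ch$. Since $UF=F$ implies $\ip F{KF}=0$, the claim on $\XX$ follows.

On $\HH$, the sum $\sum_t\ip{U^tf}{K_0U^tf}$ is telescopic and bounded by $2\|f\|^2$. Hence $KU^tf\to0$. Since $K$ has dense range, $U^tf\to0$ weakly.
\end{proof}

\section{Existence of the conductivity}

It remains to prove (C). We show that the $F_n$ converge, along subsequences, to generalized solutions of $(1-U)F=\alpha s$. We then compute $\ip{s'}F$ by pairing $F$ with a time-reversed solution. The boundary term of this pairing is controlled by $\EE$ for fast ends, and by a Hardy inequality for slow ends. We follow the last three quanta because three is the first dimension in which Hardy's inequality needs no boundary value.

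The \emph{size} $\ell$ of a configuration is the distance between its ends. Let $\XX_{\rm loc}$ be the space of families of coefficients which are square summable over the classes of each fixed size. The operators $U$, $\DD_d$ and $\DD_d'$ change the size by at most $2$, so they act on $\XX_{\rm loc}$.

Let $h_n\in\XX_{\rm loc}$ be the sum of all classes with no fast site and with $n$ quanta in total, so that $h_1=h$. For either way of pairing the sites, $h_n$ is a sum of products of the vectors \eqref{e:inv}. Hence $Uh_n=h_n$ and $\DD_dh_n=\DD_d'h_n=0$. We denote by $P_{\rm sl}$ the projection onto the configurations with a slow right end, and we set $\varpi(\ell)=(\ell+2)\log(\ell+2)$.

\begin{lemma}\label{l:hardy}
Let $F\in\XX+\mathrm{span}(h_1,h_2,h_3)$. Assume that for $n=1,2,3$, the coefficient of $F$ vanishes on one of the two classes that consist of $n$ quanta on a single site. Then
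\begin{equation}\label{e:hardy}
\|\varpi(\ell)^{-1}P_{\rm sl}F\|^2\le C\sum_{d=0}^2\big(\|\DD_dF\|^2+\|\DD_d'F\|^2\big)~.
\end{equation}
\end{lemma}
\begin{proof}
We use the classical discrete Hardy inequalities
\begin{equation}\label{e:classical}
\sum_{y\in\mathbb N^n}\frac{|u(y)|^2}{\varpi(|y|_\infty)^2}\le C\sum_{|y-y'|_1=1}|u(y)-u(y')|^2+C\,\mathbf 1_{n\le2}\,|u(0)|^2~.
\end{equation}
They hold for all $u$ if $n\le2$, and for $u\in\ell^2$ if $n=3$. (Apply the Poincar\'e inequality on two consecutive dyadic shells, and a one-dimensional Hardy inequality to the means over the shells.)

Up to a constant, the right-hand side of \eqref{e:hardy} bounds the sum of the squares of the following quantities.
\begin{itemize}
\item The differences of coefficients between configurations related by moving one quantum from $x$ to $x+1$, when all sites $y\ge x$ are slow and at most two quanta lie beyond $x+1$. Indeed, by \eqref{e:inv}, on a slow pair with a given number of quanta, $\Gamma$ subtracts from the coefficients their mean.
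\item The coefficients of the configurations which end with a fast site immediately followed by a slow site with one or two quanta. This is the term $Z$ with $d=0$.
\item The coefficients of the classes with at most three quanta on a single site. This follows from the assumption and the first point.
\end{itemize}

Given a configuration with a slow right end, we remove quanta one at a time from its right end. We stop when three have been removed, when the right end is fast, or when the configuration consists of a single quantum. Let $n\in\{0,1,2,3\}$ be the number removed, and call what remains the \emph{base}. The classes with given base and given $n$ are described by the unordered positions $y\in\mathbb N^n$ of the removed quanta. Positions are counted from the right end of the base if it is slow, and from the next site if it is fast. We have $\ell\ge|y|_\infty$.

We apply \eqref{e:classical} to the coefficients of $F$, seen as a symmetric function $u$ of $y$. The differences of $u$ are of the first kind above. If $n\le2$, then $u(0)$ is of the second or third kind. If $n=3$, then $h_1,h_2,h_3$ do not contribute to $u$, so $u\in\ell^2$. Summing over the bases and over $n$, each term is counted a bounded number of times, and \eqref{e:hardy} follows.
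\end{proof}

\begin{proposition}\label{p:C}
Property {\rm(C)} holds.
\end{proposition}
\begin{proof}
We call $F\in\XX_{\rm loc}$ \emph{admissible} if the quantities
\begin{equation}\label{e:adm}
\nout F~,\quad\nin F~,\quad\|\DD_0F\|~,\quad\|\DD_0'F\|~,\quad\|\varpi(\ell)^{-1}P_{\rm sl}F\|
\end{equation}
and their mirror versions are finite.

Let $F_n$ be as in (C). The vectors $\rho_n=(1-U)F_n$ are bounded, and hence so are the norms $\|\DD_d'F_n\|\le\|\DD_d'UF_n\|+\|\rho_n\|$. We subtract from $F_n$ a combination of $h_1,h_2,h_3$ so that Lemma~\ref{l:hardy} applies. This changes neither $\rho_n$ nor $\ip{s'}{F_n}$. The quantities \eqref{e:adm} and their mirror versions are then bounded along the sequence.

We show by induction on $\ell$ that the part of $F_n$ of size $\ell$ is bounded in $n$. The configurations with a slow or incoming end are controlled by \eqref{e:adm} and its mirror version. For those with two outgoing ends, we use $F_n=UF_n+\rho_n$. The interval between the two ends is then a union of pairs of the previous step. Such a configuration is therefore produced by $U$ only from configurations supported in the same interval. These either have smaller size or have an incoming right end, which completes the induction.

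Every subsequence thus has a further subsequence which converges weakly in each size. The limit $F$ is admissible and solves $(1-U)F=\alpha s$, and $\ip{s'}{F_n}\to\ip{s'}F$. By Proposition~\ref{p:AB}, this applies in particular to $(1-zU)^{-1}s$ as $z\uparrow1$. We may therefore fix an admissible $\hat F$ with $(1-U)\hat F=s$. Then $F'=\Theta\hat F$ solves $(1-U^*)F'=s'$, and we set $\beta=\ip{F'}s$. It remains to show that $\ip{s'}F=\alpha\beta$ for every admissible solution of $(1-U)F=\alpha s$.

Let $\delta>0$. Since $\sum_\ell1/\varpi(\ell)=\infty$, there is a finitely supported real function $\chi$ of the size such that $\chi(\ell)=1$ for $\ell\le3$ and $|\chi(\ell+1)-\chi(\ell)|\le\delta/\varpi(\ell)$. With $F''=U^*F'=F'-s'$, the two equations give
\begin{equation}\label{e:green}
\ip{s'}F-\alpha\beta=\ip{F'}{(1-U)\chi F}-\ip{F'}{\chi(1-U)F}=\ip{F''}{(U^*\chi U-\chi)F}~.
\end{equation}

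Group the sites into the pairs of the next step, and let $\bar\ell$ be the size of the support once it is completed to whole pairs. The operator $U^*\chi U-\chi$ preserves $\bar\ell$ and vanishes for $\bar\ell\le3$. For $\bar\ell>3$, the first and last occupied pairs are distinct. Let $\pi_R$ be $1\otimes P_0$ on the last pair, and let $\pi_L$ be $P_0\otimes1$ on the first. Then $\ell=\bar\ell-\pi_R-\pi_L$. With $\pi_R'=\sU^*\pi_R\sU$ and $\pi_L'=\sU^*\pi_L\sU$, we obtain
\[
U^*\chi U-\chi=\chi(\bar\ell-\pi_R'-\pi_L')-\chi(\bar\ell-\pi_R-\pi_L)=(\pi_R'-\pi_R)X_L+(\pi_L'-\pi_L)X_R~,
\]
where
\[
X_L=\chi(\bar\ell-1-\pi_L')-\chi(\bar\ell-\pi_L')~,\qquad X_R=\chi(\bar\ell-1-\pi_R)-\chi(\bar\ell-\pi_R)~.
\]
For fixed $\bar\ell$, the operator $X_L$ acts only on the first pair, $X_R$ acts only on the last, and both have norm at most $C\delta/\varpi(\bar\ell)$. We estimate the term with $X_L$. The other is treated in the same way, with the mirror bounds. The operators $\pi_R$ and $\pi_R'$ commute with the value of $A-B$ on the last pair, and we distinguish two cases.

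Where $A\ne B$, the projection $\pi_R$ selects a fast outgoing right end before the step, and $\pi_R'$ selects a fast incoming right end after the step. We apply the Cauchy--Schwarz inequality with the weight $\Lambda_+$ in the first case and $\Lambda_-$ in the second. Time reversal exchanges incoming and outgoing ends, as well as $\Lambda_+$ and $\Lambda_-$. Moreover, $F''-F'=-s'$ has no outgoing right end, and $UF-F=-\alpha s$ has no incoming right end. The contribution to \eqref{e:green} is therefore at most
\[
C\delta\,\big(\nin{\hat F}\nout F+\nout{\hat F}\nin F\big)~.
\]

Where $A=B$, we insert $I+\Gamma$ on the last pair, on both sides of $\pi_R'-\pi_R$. Since $\sU I=I$, we have $I(\pi_R'-\pi_R)I=0$. The range of $I$ on the last pair consists of vectors with a slow right end, and $\ell\le\bar\ell$. The three remaining terms thus contribute at most
\[
C\delta\,\Big(\|\DD_0F''\|\,\|\DD_0F\|+\|\DD_0F''\|\,\|\varpi(\ell)^{-1}P_{\rm sl}F\|+\|\varpi(\ell)^{-1}P_{\rm sl}F''\|\,\|\DD_0F\|\Big)~.
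\]
These norms are finite, because $\Theta\DD_0\Theta=\DD_0'$ and $\Theta$ commutes with $\ell$ and $P_{\rm sl}$.

We have shown that \eqref{e:green} is bounded by $\delta$ times a finite number independent of $\delta$. Hence $\ip{s'}F=\alpha\beta$.
\end{proof}

\section{The steady state}

We finally justify the facts about the chain of fixed length that we have used. Let $H=\sum_{x=1}^Ne_x$, and let $E$ be the projection onto the configurations supported in $\{1,\dots,N\}$, which is the conditional expectation given these sites.

\begin{lemma}\label{l:steady}
For all $N$ and all $T_L,T_R>0$, the two-step transition operator $\mathcal P$ of the open chain has a unique invariant probability measure. If $\phi\in\HH$ depends only on the sites $1,\dots,N$ and $|\phi|/(1+H)$ is bounded, then $\|(EU)^t\phi\|$ decays exponentially. At $T_L=T_R=T$, with $f=\sum_{t\ge0}(EU)^t\eps_0^+$, we have $\partial J_N/\partial T_L=\ip{j_x}f$ for $0\le x\le N$, and $\partial\mathcal T_{N,x}/\partial T_L=\ip{\eps_x^+}f$ for $1\le x\le N$.
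\end{lemma}
\begin{proof}
Consider $n=2N+2$ steps. Let $H_{\rm in}$ and $H_{\rm out}$ be the total energies of the bath sites just before and just after the steps in which they interact with the chain. Then $H(n)=H(0)+H_{\rm in}-H_{\rm out}$. By \eqref{e:model}, for $x\equiv t$, both $e_{x+1}(t)$ and $e_{x+1}(t+1)$ are at most $C(e_x(t)+e_x(t+1))$. Iterating from $x=0$ bounds $H(N+1)$, and hence gives
\begin{equation}\label{e:observe}
H(n)\le C_N(H_{\rm in}+H_{\rm out})~.
\end{equation}
Eliminating $H_{\rm out}$, we get $H(n)\le\gamma H(0)+2H_{\rm in}$ with $\gamma=C_N/(1+C_N)<1$. Thus $H$ is a Lyapunov function. Moreover, any bounded set is driven into any neighborhood of $0$, after every large enough multiple of $n$ steps, with probability bounded below uniformly on the set.

The linearization at $0$ is a unitary map from the initial state and the inputs to the final state and the outputs, and it also satisfies \eqref{e:observe}. A final state orthogonal to all those produced by the inputs comes from a solution with no input and no output, so it vanishes. The final state is therefore a submersion in the inputs at $0$. By the implicit function theorem, the $n$-step transition probabilities from points near $0$ dominate a common non-zero measure.

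Consequently, some power $\tilde{\mathcal P}$ of $\mathcal P$ satisfies $\tilde{\mathcal P}H\le\gamma H+b$, and its transition probabilities dominate a common non-zero measure on $\{H\le b'\}$ for some $b'>2b/(1-\gamma)$. By Harris' theorem \cite{HM}, there is a unique invariant probability measure $\nu$, and $\mathcal P^t\to\nu$ exponentially fast as operators for the norm $\sup|\phi|/(1+H)$. At equal temperatures, $\nu$ is the Gibbs measure and the one-step transition operator is $EU^*=\Theta EU\Theta$. This gives the decay of $(EU)^t\phi$.

Since $H$ grows by at most the energy of the inputs, $\mathcal P$ is differentiable in $T_L$ for the same operator norm. As $1$ is a simple isolated eigenvalue, $\nu$ is differentiable, with $\nu'=\sum_{t\ge0}\nu\mathcal P'\mathcal P^t$. The logarithmic derivative of the density of $\psi_0$ at $T_L=T$ is $\eps_0^+/T$. The derivative of the joint law of the chain and the bath sites, at the two parities of time, thus has density $f/T$ with respect to $\mu$. The factor $1/T$ cancels against the rescaling of the energies.
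\end{proof}

\begin{remark}\label{r:end}
The map \eqref{e:model} is generated by a time-periodic Hamiltonian, and the transported quantity is the harmonic energy $\sum_x|\psi_x|^2$. Discrete time is essential to the proof, since the last pair is then isolated from the rest of the chain during a step, which reduces the commutator estimate to two sites. We have no substitute for Lemma~\ref{l:pair} for the autonomous rotor chain of \cite{CEP,CE,CP}. The method also works in $L^2$ of a Gibbs measure. It gives Fourier's law in linear response, but says nothing about a fixed temperature difference as $N\to\infty$. Finally, the chain becomes linear as $T\to0$, and our argument does not reach low temperatures.
\end{remark}

\end{document}
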